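\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\amp}{\mathsf{a}}
\newcommand{\les}{\lesssim}
\newcommand{\less}{\lessapprox}
\newcommand{\eps}{\epsilon}
\newcommand{\inn}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}

\title{Sharp weighted square function estimates for the parabola}
\author{Claude}
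\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal exponent in the square function estimate for the parabola with respect to $\alpha$-dimensional weights, for all $0\le\alpha\le2$ and $2\le p\le4$. The upper bound comes from an estimate for arbitrary weights that sharpens a theorem of Kim and Ko. As applications, we obtain sharp fractal local smoothing estimates and the critical $L^3$ bound for the one-dimensional Schr\"odinger maximal function, up to endpoints. The method also gives the conjectured exponent $1/6$ in Wu's weighted broad $L^2$ estimate.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much the square function estimate for the parabola improves when the function is measured against a fractal weight. Let $R$ be a large power of $4$. We use $\tau$ for dyadic intervals $[c_\tau,c_\tau+s)\subset[-1,1)$ of length $|\tau|=s\in[R^{-1/2},1]$, and $\theta$ for those of length $R^{-1/2}$. Throughout, $f=\sum_\theta f_\theta$ is a function on $\R^2$ such that $\widehat{f_\theta}$ is supported in the block
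\[
\{(\xi_1,\xi_2): |\xi_1-c_\theta|\le C_0R^{-1/2},\ |\xi_2-\xi_1^2|\le C_0R^{-1}\},
\]
where $C_0$ is a fixed constant. We put $f_\tau=\sum_{\theta\subset\tau}f_\theta$ and $Sf=(\sum_\theta|f_\theta|^2)^{1/2}$. The classical estimate of C\'ordoba and Fefferman \cite{Co,Fe} is $\|f\|_4\les\|Sf\|_4$.

Kim and Ko \cite{KK} extended it to weights $H\ge0$. For $|\tau|=s$ let
\[
L_\tau=\begin{pmatrix}s^{-1}&-2c_\tau s^{-2}\\0&s^{-2}\end{pmatrix}.
\]
Let $\T_\tau$ and $\U_\tau$ consist of the images under $L_\tau$ of the dyadic squares of side $1$ and $Rs^2$, respectively, and let $\U=\bigcup_\tau\U_\tau$. Each such tile is understood to carry its interval $\tau$. Writing $H(E)=\int_EH$, set
\[
\kappa_{p,H}(U)=\max_{T\in\T_\tau,\,T\subset U}\Big(\frac{H(T)}{|T|}\Big)^{\frac14}\Big(\frac{H(U)}{|U|}\Big)^{\frac1p-\frac14},\qquad U\in\U_\tau .
\]
The main theorem of \cite{KK} states that
\begin{equation}\label{eq:KK}
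\|f\|_{L^p(Hdx)}\less\sup_{U\in\U}\kappa_{p,H}(U)\,\|Sf\|_p,\qquad 2\le p\le4 .
\end{equation}
(We place the origin at a corner of the tiles, not at a center, so that the tilings are nested.)

The quantity $\kappa_{p,H}(U)$ involves only the smallest and the largest scale inside $U$. We introduce a second quantity that involves all of them. For $U\in\U_\tau$ and $|\tau|=s$, let
\[
\inn{H}_{\alpha,U}=\max_Q\ \ell(Q)^{-\alpha}s^3H(L_\tau Q),
\]
where $Q$ runs over the dyadic squares in $L_\tau^{-1}U$ of side $\ell(Q)\ge1$. Define
\[
\kappa^*_{p,H}(U)=\inf_{\frac12\le\alpha\le2}\inn{H}_{\alpha,U}^{1/p}\,(Rs^2)^{\sigma_0(\alpha,p)},\qquad
\sigma_0(\alpha,p)=\max\Big\{\frac12-\frac2p,\ -(2-\alpha)\Big(\frac1p-\frac16\Big)\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $2\le p\le4$. For every weight $H$,
\[
\|f\|_{L^p(Hdx)}\less\sup_{U\in\U}\min\big\{\kappa_{p,H}(U),\,\kappa^*_{p,H}(U)\big\}\,\|Sf\|_p .
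\]
\end{theorem}

The principal test case in \cite{KK} is that of $\alpha$-dimensional weights, those for which
\[
\inn{H}_\alpha:=\sup_{z\in\R^2,\ \rho\ge1}\rho^{-\alpha}H(B_\rho(z))\le1 .
\]
For these, \eqref{eq:KK} gives the factor $R^{-(2-\alpha)(1/p-1/4)}$. For $1\le\alpha\le2$, this was shown to be optimal at $p=2$ and $p=4$, and a gap was left in between \cite[Remark 1.3]{KK}. Theorem \ref{thm:main} closes the gap and also covers $\alpha<1$.

\begin{theorem}\label{thm:sharp}
Let $0\le\alpha\le2$, $2\le p\le4$, and
\[
\sigma(\alpha,p)=\max\Big\{\frac12-\frac2p,\ -(2-\alpha)\Big(\frac1p-\frac16\Big),\ -\frac{\max(2-\alpha,\,3-2\alpha)}{2p}\Big\}.
\]
If $\inn{H}_\alpha\le1$, then
\[
\|f\|_{L^p(Hdx)}\less R^{\sigma(\alpha,p)}\|Sf\|_p .
\]
The exponent cannot be lowered for any $\alpha$ and $p$.
\end{theorem}

This is a power improvement over \eqref{eq:KK} whenever $0<\alpha<2$ and $2<p<4$. For example, at $\alpha=1$ and $p=3$ the factor $R^{-1/12}$ becomes $R^{-1/6}$. In Section \ref{sec:app} we deduce sharp fractal local smoothing estimates and the $L^3$ bound for the Schr\"odinger maximal function.

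The closest earlier work beyond \cite{KK} concerns broad estimates for the extension operator $Eg(x,t)=\int_{-1}^1e^{i(x\xi+t\xi^2)}g(\xi)\,d\xi$. Let $\Sigma$ be a partition of $[-1,1]$ into intervals of equal length, and let $\Br_AEg(z)$ be the $A$-th largest of the numbers $|E(g1_I)(z)|$, $I\in\Sigma$. For one-dimensional sets $X$, Wu \cite{Wu} proved $\|\Br_AEg\|_{L^2(X)}\less|X|^{2/9}\|g\|_2$ and observed that no exponent below $1/6$ is possible. Cao, Guo, Li and Wang \cite{CGLW} treated sets of other dimensions. Zhao and Zhao \cite{ZZ} lowered $2/9$ to $13/62$ and conjectured that $1/6$ is correct. We prove their conjecture.

\begin{theorem}\label{thm:broad}
There is an absolute constant $C$ with the following property. Let $0<\eps'<\eps<1/4$, $\#\Sigma\le R^\eps$ and $A\ge R^{\eps'}$. If $X\subset B_R$ is a union of unit squares with $\inn{1_X}_1\les1$, then
\[
\|\Br_AEg\|_{L^2(X)}\le C_{\eps,\eps'}R^{C\eps}\,|X|^{1/6}\|g\|_2 .
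\]
\end{theorem}

\begin{remark}
We do not remove the $R^\eps$ losses, and we treat only the parabola. Theorem \ref{thm:sharp} is optimal for the class of $\alpha$-dimensional weights; we do not claim that Theorem \ref{thm:main} is optimal for each individual weight.
\end{remark}

The proofs rest on two deep results: the Furstenberg set theorem of Ren and Wang \cite{RW} (see also \cite{OS}) and the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite{GIOW}. The idea of combining them is due to Wang and Wu \cite{WW1}, and Wu \cite{Wu} brought it to weighted problems. Here we use both at every scale. We follow a large value of $f$ through a long chain of wave packet decompositions and record the resulting configuration of points and directions by a few Lipschitz functions, which we call a profile. The three-parameter cells used for this, and the passage to a limiting Lipschitz function, are modeled on the work of Cohen, Pohoata and Zakharov \cite{CPZ}. The theorems then become inequalities for profiles. The main new step is a maximum principle, Lemma \ref{lem:descent}.

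\subsection*{Organization of the paper}
Section \ref{sec:app} derives the upper bound in Theorem \ref{thm:sharp} and the applications. Section \ref{sec:profile} defines profiles and proves the inequalities they satisfy. Section \ref{sec:main} constructs a profile from a function and proves Theorem \ref{thm:main}. Theorem \ref{thm:broad} is proved in Section \ref{sec:broad}, and the lower bounds in Section \ref{sec:ex}. Appendix \ref{sec:step} contains the proof of a one-step wave packet lemma.

\subsubsection*{Notations}
We write $A\les B$ for $A\le CB$, and $A\less B$ if $A\le C_\eps R^\eps B$ for every $\eps>0$. Constants may depend on $p$, $\alpha$ and $C_0$, but never on $f$ or $H$. The concentric dilate of a parallelogram $T$ by a factor $\rho$ is $\rho T$.

\section{Proof of Theorem \ref{thm:sharp} and some applications}\label{sec:app}

\subsection{The upper bound in Theorem \ref{thm:sharp}}
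For $\alpha\le1/2$ we have $\sigma(\alpha,p)=\frac12-\frac2p=\sigma(\frac12,p)$, so we may assume $\alpha\ge1/2$. Let $|\tau|=s$ and $\ell(Q)=\rho\ge1$. The parallelogram $L_\tau Q$ can be covered by $O(s^{-1})$ balls of radius $\rho s^{-1}$, and also by $O(1)$ balls of radius $\rho s^{-2}$. Hence $\inn{H}_{\alpha,U}\les s^{e}$ with $e=\max(2-\alpha,3-2\alpha)$, and
\[
\kappa^*_{p,H}(U)\les s^{e/p}(Rs^2)^{\sigma_0(\alpha,p)}\le\max\{R^{\sigma_0(\alpha,p)},R^{-e/(2p)}\}=R^{\sigma(\alpha,p)},
\]
because a power of $s$ is largest at $s=1$ or $s=R^{-1/2}$. Now apply Theorem \ref{thm:main}. \qed

\subsection{Weighted estimates for the Schr\"odinger equation}
Let
\[
e^{-it\partial_x^2}u(x)=(2\pi)^{-1}\int e^{i(x\xi+t\xi^2)}\widehat u(\xi)\,d\xi,
\]
and define $\inn{\mu}_\alpha$ for measures as for weights. The next result is the sharp form of \cite[Corollary 2.3]{KK}.

\begin{coro}\label{cor:freq}
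Let $0\le\alpha\le2$, $2\le p\le4$ and $\inn{\mu}_\alpha\le1$. If $\widehat u$ is supported in $[-1,1]$, then
\[
\|e^{-it\partial_x^2}u\|_{L^p(\R\times[0,R],\mu)}\less R^{\sigma(\alpha,p)+1/p}\|u\|_{L^p(\R)},
\]
and the exponent cannot be lowered.
\end{coro}

\begin{proof}
Let $f=\psi(t/R)e^{-it\partial_x^2}u$, where $\psi$ is a Schwartz function with $|\psi|\sim1$ on $[-1,1]$ and $\widehat\psi$ supported in $[-1,1]$. Define $f_\theta$ by a smooth partition of unity in $\xi$. The Nikodym maximal estimate gives $\|Sf\|_p\less R^{1/p}\|u\|_p$; see \cite[Proposition 5.2]{KK}. Also $|f|^p\les|f|^p*(1+|\cdot|)^{-10}$, and $H=\mu*(1+|\cdot|)^{-10}$ satisfies $\inn{H}_\alpha\les1$. Theorem \ref{thm:sharp} gives the estimate. Sharpness is proved in Section \ref{sec:ex}.
\end{proof}

\subsection{Fractal local smoothing estimates}
Let $[\mu]_\alpha$ be the supremum of $\rho^{-\alpha}\mu(B_\rho(z))$ over all $z$ and all $\rho>0$. Let $[\mu]_{\beta,\mathrm{par}}$ be the supremum of $\rho^{-\beta}\mu(I\times J)$ over intervals with $|I|=2\rho$ and $|J|=2\rho^2$. We consider the estimate
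\begin{equation}\label{eq:fls}
\|e^{-it\partial_x^2}u\|_{L^p(\R\times[0,1],\mu)}\le C\|(1-\partial_x^2)^{\gamma/2}u\|_{L^p(\R)}.
\end{equation}
Put
\begin{align*}
\gamma(\alpha,p)&=\begin{cases}
\max\{1-\frac{2\alpha}p,\ \frac{2-\alpha}p,\ \frac{2-\alpha}3\},&1\le\alpha\le2,\\[2pt]
\max\{1-\frac{\alpha+1}p,\ \frac\alpha p,\ \frac{2-\alpha}3-\frac{1-\alpha}p\},&0\le\alpha\le1,
\end{cases}\\
\gamma_{\mathrm{par}}(\beta,p)&=\begin{cases}
\max\{1-\frac{\beta+1}p,\ \frac{3-\beta}{2p},\ \frac{3-\beta}6\},&1\le\beta\le3,\\[2pt]
\gamma(\beta,p),&0\le\beta\le1.
\end{cases}
\end{align*}
The following closes the gaps in \cite[Theorems 2.4 and 2.5]{KK}.

\begin{coro}\label{cor:fls}
Let $2\le p\le4$. The estimate \eqref{eq:fls} holds uniformly over measures with $[\mu]_\alpha\le1$ if $\gamma>\gamma(\alpha,p)$, and does not if $\gamma<\gamma(\alpha,p)$. The same is true for measures with $[\mu]_{\beta,\mathrm{par}}\le1$, with threshold $\gamma_{\mathrm{par}}(\beta,p)$.
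\end{coro}

\begin{proof}
By a Littlewood--Paley decomposition we may assume that $\widehat u$ is supported in $[-R,R]$. Let $\mu_R$ be the image of $\mu$ under $(x,t)\mapsto(Rx,R^2t)$. By \cite[Lemma 5.1]{KK}, $\inn{R^\vartheta\mu_R}_\alpha\les1$, where
\begin{equation}\label{eq:vartheta}
\begin{cases}\vartheta=\max(\alpha,2\alpha-1)&\text{in the Euclidean case},\\
\vartheta=\beta,\ \alpha=\min(\beta,\frac{\beta+1}2)&\text{in the parabolic case}.\end{cases}
\end{equation}
Corollary \ref{cor:freq} at scale $R^2$ bounds the left side of \eqref{eq:fls} by $R^{2\sigma(\alpha,p)+(3-\vartheta)/p+\eps}\|u\|_p$. Apart from $\eps$, this exponent is the stated threshold. Necessity is proved in Section \ref{sec:ex}.
\end{proof}

The measure induced by $dx$ on the graph of a measurable function $t(x)$ has $[\mu]_1\le2$. Linearizing the supremum therefore gives the following.

\begin{coro}\label{cor:max}
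If $2\le p\le4$ and $\gamma>\max(1/p,\,1-2/p)$, then
\[
\Big\|\sup_{0<t<1}|e^{-it\partial_x^2}u|\Big\|_{L^p(\R)}\les\|(1-\partial_x^2)^{\gamma/2}u\|_{L^p(\R)}.
\]
\end{coro}

Lee, Rogers and Seeger \cite[Conjecture 1.6]{LRS} conjectured such an estimate, in a Besov form with $\gamma=1-2/p$, for all $p>3$. Wu \cite{Wu} proved it for $p>18/5$, and the exponent of \cite{ZZ} corresponds to $p=31/9$. Corollary \ref{cor:max} reaches $p=3$, with an arbitrarily small loss of derivatives.

\section{Multiscale profiles}\label{sec:profile}

This section is elementary and involves no Fourier analysis. The letters $\beta$ and $\gamma$ now denote non-concentration exponents.

\subsection{Definition and main inequalities}
Let $\Delta=\{(a,b):0\le b\le a,\ a+b\le1\}$.

\begin{defn}
A \emph{profile} consists of Lipschitz functions $F$ on $\Delta$ and $m,d$ on $[0,1/2]$, all vanishing at the origin, and a function $k(a,b;y)$ defined for $(a,b)\in\Delta$ and $0\le y\le(a-b)/2$. With the notation
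\begin{gather*}
\cN(a,b;y)=F(a,b)-F(a-y,b),\qquad G(2b)=F(b,b)+m(b)+d(b)-b,\\
V(a,b)=a-F(a,b)+G(a+b),
\end{gather*}
we require the following for all admissible arguments and all $b\le b'$.
\begin{enumerate}[(P1)]
\item $0\le d(b')-d(b)\le m(b')-m(b)\le b'-b$, and $0\le k(a,b;y)\le\cN(a,b;y)\le2y$.
\item $G(2b')-G(2b)\le2(b'-b)-2(d(b')-d(b))$.
\item $k(a,b;y)\ge G(a+b)-G(a+b-y)$, and
\[
k(a,b;y)\ge F(a-y,b+y)-F(a-y,b)+m(b+y)-m(b).
\]
\item $k(a,b;y+y')\le k(a,b;y)+k(a-y,b;y')$.
\item Let $\beta\ge0$ and $\gamma>0$. If $\cN(a,b;y')\ge\beta y'$ and $m(b+y')-m(b)\ge\gamma y'$ for all $0\le y'\le y$, then
\[
\cN(a,b;y)-k(a,b;y)\ge\min\{\beta,\tfrac{\beta+\gamma}2,1\}\,y .
\]
\end{enumerate}
The profile is \emph{broad} if, for some $\eta>0$, $m(b)\ge\eta b$ for all $b$.
\end{defn}

In the application, $R^{m(b)}$ intervals of length $R^{-b}$ contribute to $f$ at a typical point of a level set, and $R^{d(b)}$ is the gain from their constructive interference. An $R^a\times R^{a+b}$ parallelogram contains $R^{F(a,b)+m(b)}$ relevant points. After it is rescaled to the unit square, these occupy $R^{\cN}$ squares of side $R^{-y}$, with $R^{k}$ of them on a typical tube. Property (P2) comes from refined decoupling and (P5) from the Furstenberg set theorem. Note that
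\begin{equation}\label{eq:diag}
V(b,b)=m(b)+d(b)\le2m(b).
\end{equation}

\begin{prop}\label{prop:profile}
Consider a broad profile, and let $\Lambda_\alpha=\max_{0\le a\le1}(F(a,0)-\alpha a)$.
\begin{enumerate}[(i)]
\item $G(1)\le\frac12F(1,0)$.
\item If $\frac12\le\alpha\le2$, $\nu=\frac{2-\alpha}3$ and $0\le r\le1$, then
\[
G(1)+r\min_{0\le b\le1/2}V(1-b,b)\le\Lambda_\alpha+\max\{r,\ 1-2\nu+r\nu\}.
\]
\item $3G(1)\le F(1,0)+2\Lambda_1$.
\end{enumerate}
\end{prop}

\subsection{Incidence estimates}
The next two lemmas amount to a profile version of the two-ends Furstenberg inequality of Wang and Wu \cite{WW1,WW2}. Their proofs use the familiar device of cutting a Lipschitz function into pieces according to slope \cite{KS,OS}.

\begin{lemma}\label{lem:KT}
Let $\ell\le(a-b)/2$ and $\gamma>0$, and suppose that $m(b+y)-m(b)\ge\gamma y$ for $0\le y\le\ell$. Then $k(a,b;\ell)\le\frac12\cN(a,b;\ell)$. If also $\gamma\le\min(\alpha,2-\alpha)$, then
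\[
k(a,b;\ell)\le\frac{\alpha-\gamma}2\,\ell+\max_{0\le y\le\ell}\big[F(a-\ell+y,b)-F(a-\ell,b)-\alpha y\big].
\]
\end{lemma}

\begin{proof}
The function $h(y)=F(a-\ell+y,b)$ is nondecreasing and $2$-Lipschitz on $[0,\ell]$. Fix an integer $I$ and put $\beta_i=2(1-i/I)$ for $0\le i\le I$. Let $y_i$ maximize $h(y)-\beta_iy$, with $y_0=0$ and $y_I=\ell$. Then $\ell_i=y_i-y_{i-1}\ge0$, and by maximality
\[
h(y_i)-h(y)\ge\beta_i(y_i-y)\ \text{ for }y\le y_i,\qquad h(y_i)-h(y_{i-1})\le\beta_{i-1}\ell_i .
\]
Apply (P5) to each interval $[y_{i-1},y_i]$ and sum using (P4). This gives
\[
k(a,b;\ell)\le\sum_i\varphi(\beta_i)\ell_i+\frac{2\ell}I,\qquad\varphi(\beta)=\max\Big\{0,\frac{\beta-\gamma}2,\beta-1\Big\}.
\]
The first claim follows from $\varphi(\beta)\le\beta/2$ as $I\to\infty$. For the second, the hypothesis on $\gamma$ gives $\varphi(\beta)\le\frac{\alpha-\gamma}2+(\beta-\alpha)_+$. Moreover $\sum_i(\beta_i-\alpha)_+\ell_i\le h(y_j)-h(0)-\alpha y_j$, where $j$ is the last index with $\beta_j\ge\alpha$.
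\end{proof}

\begin{lemma}\label{lem:twoends}
Consider a broad profile, and let $0<\gamma\le\min(\alpha,2-\alpha)$ and $(a,b)\in\Delta$. Suppose that the minimum of $m(b')-\gamma b'$ over $[0,b]$ is attained at $b$. Then
\[
F(a,b)+\tfrac32m(b)\le\Lambda_\alpha+\alpha a+\tfrac\alpha2b .
\]
\end{lemma}

\begin{proof}
Put $\Lambda(b')=\max_{b'\le a'\le1-b'}[F(a',b')+m(b')-\alpha a']$, so that $\Lambda(0)=\Lambda_\alpha$. Suppose that $m(b'+y)-m(b')\ge\gamma'y$ for $0\le y\le\ell$, where $0<\gamma'\le\gamma$. If $(a',b'+\ell)\in\Delta$, then (P3) and Lemma \ref{lem:KT} give
\begin{align*}
F(a',b'+\ell)+m(b'+\ell)&\le F(a',b')+m(b')+k(a'+\ell,b';\ell)\\
&\le\Lambda(b')+\alpha a'+\tfrac{\alpha-\gamma'}2\ell .
\end{align*}
Thus $\Lambda(b'+\ell)\le\Lambda(b')+\frac{\alpha-\gamma'}2\ell$.

Choose $0<\gamma_0<\dots<\gamma_I=\gamma$ with gaps at most $1/I$ and with $m(b')\ge\gamma_0b'$ for all $b'$. Let $b_i$ minimize $m(b')-\gamma_ib'$ over $[0,b]$, with $b_0=0$ and $b_I=b$. The $b_i$ are nondecreasing, the preceding inequality applies on $[b_i,b_{i+1}]$ with $\gamma'=\gamma_i$, and $m(b_{i+1})-m(b_i)\le\gamma_{i+1}(b_{i+1}-b_i)$. Summing over $i$ yields
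\[
\Lambda(b)\le\Lambda_\alpha+\tfrac\alpha2b-\tfrac12m(b)+1/I .
\]
Let $I\to\infty$.
\end{proof}

\subsection{A maximum principle}
Fix $\frac12<\alpha<2$, and put
\[
\nu=\frac{2-\alpha}3\in(0,\tfrac12),\qquad r_0=\frac{1-2\nu}{1-\nu}\in(0,1).
\]
We subtract from $G$, $V$ and $m$ the linear functions that we expect to be extremal:
\[
g(c)=G(c)-(1-2\nu)c,\qquad w(a,b)=V(a,b)-\nu(a+b),\qquad\tilde m(b)=m(b)-\nu b .
\]
Then \eqref{eq:diag} reads $w(b,b)\le2\tilde m(b)$, and the conclusion of Lemma \ref{lem:twoends} reads
\begin{equation}\label{eq:twoends}
g(a+b)\le\Lambda_\alpha+w(a,b)-\tfrac32\tilde m(b).
\end{equation}
Define
\begin{align*}
\Psi(a,b)&=g(a+b)+r_0w(a,b)-\frac{r_0}\nu\tilde m(b)\\
&=(1+r_0)G(a+b)-r_0F(a,b)-\frac{r_0}\nu m(b).
\end{align*}
The two expressions agree because $r_0(1-\nu)=1-2\nu$.

\begin{lemma}\label{lem:descent}
For every $(a_0,b_0)\in\Delta$ there is $(a,b)\in\Delta$ with $b\ge b_0$ and $a+b\le a_0+b_0$ such that
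\[
\Psi(a,b)\ge\Psi(a_0,b_0)\qquad\text{and}\qquad w(a,b)\le w(b,b).
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$, and let $(a,b)$ maximize $\Psi(a,b)-\eta a$ over the part of $\Delta$ where $b\ge b_0$ and $a+b\le a_0+b_0$. We show that $w(a,b)\le w(b,b)$. The lemma then follows by compactness as $\eta\to0$.

We may assume $a>b$. Put $c=a+b$ and $\ell=(a-b)/2$. For $0<y\le\ell$ abbreviate
\[
\cN(y)=\cN(a,b;y),\qquad v(y)=\cN(y)-k(a,b;y)\ge0,\qquad m_y=m(b+y)-m(b).
\]
Comparison with the point $(a-y,b)$ gives $(1+r_0)(G(c)-G(c-y))-r_0\cN(y)\ge\eta y$. By the first inequality in (P3),
\begin{equation}\label{eq:move1}
\cN(y)\ge(1+r_0)v(y)+\eta y .
\end{equation}
The second inequality in (P3) says that
\begin{equation}\label{eq:tubes}
F(a,b)-F(a-y,b+y)\ge v(y)+m_y .
\end{equation}
Comparison with the point $(a-y,b+y)$ therefore gives $\frac{r_0}\nu m_y-r_0(v(y)+m_y)\ge\eta y$. Since $\nu/(1-\nu)=1-r_0$, this means
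\begin{equation}\label{eq:move2}
m_y\ge(1-r_0)v(y)+\eta'y,\qquad\eta'=(1-r_0)\eta/r_0>0 .
\end{equation}

Let $\rho=\inf_{0<y\le\ell}v(y)/y$. By \eqref{eq:move1} and \eqref{eq:move2}, (P5) applies for every $y\le\ell$ with
\[
\beta=(1+r_0)\rho+\eta,\qquad\gamma=(1-r_0)\rho+\eta'.
\]
Hence $\rho\ge\min\{\beta,\frac{\beta+\gamma}2,1\}$. Both $\beta$ and $\frac{\beta+\gamma}2$ exceed $\rho$, so $\rho\ge1$. In particular $v(\ell)\ge\ell$.

Now use \eqref{eq:tubes} with $y=\ell$, noting that $a-\ell=b+\ell=c/2$. We get
\[
V(a,b)\le V(\tfrac c2,\tfrac c2)-m_\ell=d(\tfrac c2)+m(b),
\]
that is, $V(a,b)-V(b,b)\le d(c/2)-d(b)$. By (P2),
\[
G(c)-G(2b)\le(a-b)-2\big(V(a,b)-V(b,b)\big).
\]
Equivalently, $g(c)-g(2b)\le-2(w(a,b)-w(b,b))$. Comparison with the point $(b,b)$ finally gives
\[
0\le\Psi(a,b)-\Psi(b,b)\le(r_0-2)\big(w(a,b)-w(b,b)\big),
\]
and so $w(a,b)\le w(b,b)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:profile}}
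(i) By (P3) and Lemma \ref{lem:KT},
\[
G(c)-G(c/2)\le k(c,0;c/2)\le\tfrac12\big(F(c,0)-F(c/2,0)\big).
\]
Sum over $c=1,\frac12,\frac14,\dots$.

(ii) By continuity in $\alpha$ we may assume $\frac12<\alpha<2$. Let $g^*=\max_{[0,1]}g$. Given $c\in[0,1]$, let $b_0$ minimize $\tilde m$ over $[0,c/2]$, so that $\tilde m(b_0)\le0$. Apply Lemma \ref{lem:descent} at $(c-b_0,b_0)$. The resulting point has $b\le c/2$, so $\tilde m(b)\ge\tilde m(b_0)$. Since $w(a,b)\le2\tilde m(b)$ and $2-1/\nu<0$,
\[
\Psi(c-b_0,b_0)\le g^*+r_0(2-1/\nu)\tilde m(b)\le g^*+r_0(2-1/\nu)\tilde m(b_0).
\]
This says that
\begin{equation}\label{eq:key}
g(c)+r_0w(c-b_0,b_0)\le g^*+2r_0\tilde m(b_0).
\end{equation}

First choose $c$ with $g(c)=g^*$. Then \eqref{eq:key} gives $w(c-b_0,b_0)\le2\tilde m(b_0)$. As $\nu\le\min(\alpha,2-\alpha)$, Lemma \ref{lem:twoends} applies at $(c-b_0,b_0)$ with $\gamma=\nu$, and \eqref{eq:twoends} gives
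\[
g^*\le\Lambda_\alpha+\tfrac12\tilde m(b_0)\le\Lambda_\alpha .
\]
Next choose $c=1$, and write $V_*=\min_bV(1-b,b)$. We obtain
\[
g(1)\le\Lambda_\alpha,\qquad g(1)+r_0(V_*-\nu)\le\Lambda_\alpha .
\]
For $r\le r_0$, a convex combination gives $G(1)+rV_*\le\Lambda_\alpha+1-2\nu+r\nu$. For $r\ge r_0$, we use $1-2\nu+r_0\nu=r_0$ and $V_*\le V(\frac12,\frac12)\le1$ to get $G(1)+rV_*\le\Lambda_\alpha+r$.

(iii) Take $\alpha=1$, so that $\nu=\frac13$ and $r_0=\frac12$. By (P1), Lemma \ref{lem:twoends} applies with $\gamma=1$ at every point of $\Delta$. Let $(a,b)$ be given by Lemma \ref{lem:descent} at $(1,0)$. Then
\[
\tfrac32G(1)-\tfrac12F(1,0)=\Psi(1,0)\le\Psi(a,b)\le\Lambda_1+\tfrac32w(a,b)-3\tilde m(b)\le\Lambda_1 .
\]
This completes the proof. \qed

\subsection{Rescaling a profile}\label{sec:rescale}
Let $0\le b_*<1/2$ and $L=1-2b_*$. Replace $F(a,b)$ by
\[
L^{-1}\big[F(b_*+La,b_*+Lb)-F(b_*,b_*)\big],
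\]
treat $m$ and $d$ in the same way, and replace $k(a,b;y)$ by $L^{-1}k(b_*+La,b_*+Lb;Ly)$. The result is again a profile. Its function $G$ is $L^{-1}[G(2b_*+Lc)-G(2b_*)]$, and $V$ transforms like $F$. If $b_*$ minimizes $m(b)-\eta b$ over $[0,1/2]$ for some $\eta>0$, then the new profile is broad and $d(b_*)\le m(b_*)\le\eta$.

\section{Weighted square function estimates}\label{sec:main}

A Galilean transformation carries the tilings for $\tau\subset[-1,0)$ onto those for $\tau\subset[0,1)$. We may therefore assume that $f_\theta=0$ unless $\theta\subset[0,1)$.

\subsection{Tools}
A family of $\rho$-squares or $\rho$-intervals is a \emph{$(\rho,\beta,C)$-set} if each ball of radius $\rho'\ge\rho$ meets at most a fraction $C(\rho')^\beta$ of its members.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{thm:RW}
Given $0<\beta\le2$, $0<\gamma\le1$ and $\eps>0$, there is $\eta>0$ such that the following holds for all small $\rho$. Let $\mathcal P$ be a nonempty $(\rho,\beta,\rho^{-\eta})$-set of squares in $[0,1]^2$, and let $\mathcal T$ be a family of essentially distinct $\rho$-tubes. Suppose that each square of $\mathcal P$ meets $M$ tubes of $\mathcal T$ whose directions form a $(\rho,\gamma,\rho^{-\eta})$-set. Then
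\[
\#\mathcal T\ge\rho^{-\min\{\beta,\frac{\beta+\gamma}2,1\}+\eps}M .
\]
\end{theorem}

Fix a real Schwartz function $\chi$ with $\widehat\chi$ supported near $0$, $\chi\sim1$ on $[0,1]^2$, and $\sum_{z\in\Z^2}\chi(\cdot-z)^2=1$. For a tile $T=L_\tau(z+[0,1)^2)$ put
\[
\chi_T=\chi(L_\tau^{-1}\cdot-z),\qquad\amp(T)=\|\chi_Tf_\tau\|_\infty .
\]
We use refined decoupling in the following form. It is obtained from \cite[Theorem 4.2]{GIOW}, with $p=6$ and scale $K^2$, by summing over squares of side $K^2$; see also \cite{CLPY}.

\begin{theorem}\label{thm:RD}
Let $\V$ be a finite set of tiles belonging to intervals of length $K^{-1}$. For $W\in\V$, let $f_W$ have Fourier support in a bounded dilate of the corresponding $K^{-1}\times K^{-2}$ block, and suppose that $|f_W|\le\varrho|\chi_W|$. Let $\delta>0$ and $n\ge1$. If each point of a set $Z$ lies in at most $n$ of the dilates $K^\delta W$, then
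\[
\int_Z\Big|\sum_{W\in\V}f_W\Big|^6\le C_\delta K^{\delta}\,n^2\varrho^6K^3\,\#\V .
\]
\end{theorem}

\subsection{One step of the decomposition}
Fix a large integer $N$, put $\delta=1/N$, and let $K$ be the largest power of $2$ with $K^{2N}\le R$. We assume that $R$ is large in terms of $N$. We write $A\preceq B$ for $A\le C_NK^{C\delta}B$, with $C$ absolute. Factors depending only on $N$ will be harmless, so we treat $R$ as equal to $K^{2N}$. (Merging the $\theta$ into intervals of length $K^{-N}$ increases $Sf$ by a factor of at most $2^{N/2}$.)

Intervals of length $K^{-j}$, and their tiles, are said to have \emph{level} $j$. Let $T\in\T_\tau$ have level $j<N$. Let $\widehat T\supset T$ be the image under $L_\tau$ of a dyadic square of side $K$. For a tile $W$ of level $j+1$ whose interval lies in $\tau$, write
\[
T\to W\quad\text{if}\quad\widehat T\cap K^\delta W\ne\emptyset .
\]
In that case $4K^\delta T\subset4K^\delta W$.

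\begin{lemma}\label{lem:step}
Suppose that $\|f_\theta\|_\infty\les1$ for all $\theta$. Let $\tau$ have level $j<N$, and let $Y\subset\T_\tau$ be a finite nonempty set of tiles with $\amp(T)\ge\lambda\ge R^{-20}$. Then there are $Y'\subset Y$ with $\#Y\preceq\#Y'$, a set $\W$ of tiles of level $j+1$, and dyadic numbers $n,D\ge1$ with $D\preceq n\preceq K$, such that the following hold.
\begin{enumerate}[(a)]
\item Each $W\in\W$ has $\amp(W)^2\ge\lambda^2/(nD)$. For each $T\in Y'$, the number of $W\in\W$ with $T\to W$ lies in $[n,2n)$.
\item For each $W\in\W$, the number of $T\in Y'$ with $T\to W$ is $\preceq(K/D)^3$.
\item Of the tiles counted in (b), the number in any one slab $\R\times J$ with $|J|=K^{2j}$ is $\preceq K/D$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{sec:step}.

\subsection{The profile of a level set}

\begin{prop}\label{prop:extract}
Let $2\le p\le4$ and $r=p/2-1$. Suppose that for a sequence of $R\to\infty$ we are given
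\begin{itemize}
\item a function $f$ with $\|Sf\|_p\les1$, and a number $\lambda\ge R^{-10}$;
\item a nonempty set $X$ of unit dyadic squares $q$, lying in a square of side $R$, with $\amp(q)\ge\lambda$;
\item a measure $\mu$ with $\mu(q)\sim1$ for $q\in X$.
\end{itemize}
Then there is a profile such that, along a subsequence, $\#X=R^{F(1,0)+o(1)}$ and the following hold for each $b\in[0,1/2]$.
\begin{enumerate}[(i)]
\item $\lambda^p\,\#X\le R^{G(1)-1+rV(1-b,b)+o(1)}$.
\item There are $\tau$ with $|\tau|=R^{-b+o(1)}$ and $U\in\U_\tau$ such that, uniformly in $a\in[b,1-b]$, some dyadic square $Q\subset L_\tau^{-1}U$ of side $R^{a-b+o(1)}\ge1$ satisfies
\[
\mu(L_\tau Q)\ge R^{F(a,b)+m(b)-o(1)} .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For each $N$, take $R$ from the sequence so large that every factor $C_N(\log R)^{C_N}$ below is at most $K^\delta$. We will let $N\to\infty$. Then $K=R^{o(1)}$, and a product of $N$ losses of type $\preceq$ is also $R^{o(1)}$. Bernstein's inequality gives $\|f_\theta\|_\infty\les1$.

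\smallskip
\emph{Step 1: paths.} We construct sets $\Omega_j$ of paths $T_0\to\dots\to T_j$ with $T_0\in X$, and numbers $\lambda_j$, $P_j$. For every path in $\Omega_j$, we will have $\amp(T_j)\ge\lambda_j$, and the number of paths in $\Omega_j$ ending at $T_j$ will lie in $[P_j,2P_j)$. Start with $\Omega_0=X$, $\lambda_0=\lambda$ and $P_0=1$.

Given $\Omega_j$, apply Lemma \ref{lem:step} to the final tiles in each $\T_\tau$. Pigeonhole the intervals $\tau$ so that $(n,D)$ has a common value $(n_j,D_j)$. Extend each path ending in one of the retained sets $Y'$ by every $W\in\W$ with $T_j\to W$. Pigeonhole once more to fix $P_{j+1}$, and put $\lambda_{j+1}^2=\lambda_j^2/(n_jD_j)$. As $n_jD_j\preceq K^2$, we always have $\lambda_j\ge R^{-20}$. Each path has at most $2n_j$ extensions, and
\begin{equation}\label{eq:paths}
n_j\#\Omega_j\preceq\#\Omega_{j+1},\qquad P_{j+1}\preceq(K/D_j)^3P_j .
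\end{equation}
Along any path, $T_i\subset4K^\delta T_j$ for $i\le j$.

Write $M_j=n_0\cdots n_{j-1}$. After passing to a subsequence, $\log_RM_j$ and $\log_R(D_0\cdots D_{j-1})$, as functions of $b=j/(2N)$, converge uniformly to functions $m(b)$ and $d(b)$. These satisfy the first part of (P1).

\smallskip
\emph{Step 2: cells.} Let $\Omega$ be the set of pairs consisting of a path in $\Omega_N$ and a point $(x,t)\in T_0$. Give it the measure $M_N^{-1}\times(\text{counting measure})\times\mu$. Its total mass is $R^{o(1)}\#X$. To each element attach the frequency $\xi=c_\theta$, where $\theta$ is the interval of $T_N$.

Call $(a,c,b)\in[0,1]^2\times[0,1/2]$ \emph{admissible} if $c\le a+b$. For admissible triples in $(\frac1{2N}\Z)^3$, an \emph{$(a,c,b)$-cell} is a subset of $\Omega$ of the form
\[
\{\xi\in\tau,\ t\in J,\ x+2c_\tau t\in I\},
\]
where $\tau,J,I$ are dyadic intervals of lengths $R^{-b},R^c,R^a$. By admissibility, two elements of one cell satisfy
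\[
|\xi-\xi'|\le R^{-b},\qquad|t-t'|\le R^c,\qquad|x-x'+2\xi(t-t')|\le3R^a .
\]
Conversely, the elements so related to a fixed element lie in $O(1)$ cells. We say that $(a,c,b)$ is \emph{finer} than $(a',c',b')$ if $a\le a'$, $c\le c'$ and $b\ge b'$. A finer cell meets $O(1)$ coarser cells. Two admissible triples $\mathbf p,\mathbf q$ have a coarsest common refinement $\mathbf p\wedge\mathbf q$, which is admissible. The intersection of a $\mathbf p$-cell and a $\mathbf q$-cell meets $O(1)$ cells of type $\mathbf p\wedge\mathbf q$.

There are $N'=O(N^3)$ partitions into cells, each with $R^{O(1)}$ members. Discard the cells of mass below $R^{-C}$. By pigeonholing, there is a subset carrying a fraction $\eps_0\ge(C\log R)^{-N'}$ of the mass such that, in each partition, the cells meeting it have the same mass up to a factor of $2$. Now repeatedly delete what remains of any cell that retains less than a fraction $\eps_0/(2N')$ of its original mass. This removes at most half of the mass of the subset. Call the remaining set $\Omega^*$, and call a cell \emph{occupied} if it meets $\Omega^*$. All occupied $\mathbf p$-cells have $\Omega^*$-mass $R^{\phi_N(\mathbf p)+o(1)}$ for some number $\phi_N(\mathbf p)$.

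If $\mathbf p$ is finer than $\mathbf r$, an occupied $\mathbf r$-cell therefore meets $R^{\phi_N(\mathbf r)-\phi_N(\mathbf p)+o(1)}$ occupied $\mathbf p$-cells. This number is trivially $O(R^{C|\mathbf r-\mathbf p|})$. So along a subsequence $\phi_N$ converges uniformly to a Lipschitz function $\phi$ on the admissible triples, which is smaller at finer triples.

Let $\mathbf p$ and $\mathbf q$ be finer than $\mathbf r$. Count the occupied $\mathbf p\wedge\mathbf q$-cells meeting an $\mathbf r$-cell by pairs consisting of a $\mathbf p$-cell and a $\mathbf q$-cell. This gives
\begin{equation}\label{eq:submod}
\phi(\mathbf p)-\phi(\mathbf p\wedge\mathbf q)\le\phi(\mathbf r)-\phi(\mathbf q).
\end{equation}
In particular, for $c\le c'$,
\begin{equation}\label{eq:time}
\phi(a,c',b)-\phi(a,c,b)\ \text{ does not increase when $a$ decreases and $b$ increases.}
\end{equation}
We define
\[
F(a,b)=\phi(a,a+b,b),\qquad k(a,b;y)=\phi(a-y,a+b,b+y)-\phi(a-y,a+b-y,b+y).
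\]

\smallskip
\emph{Step 3: cells and paths.} Let $b=j/(2N)\le b'=j'/(2N)$. Given $T_i$ and the interval of $T_{i+1}$, there are $O(K^{2\delta})$ choices of $T_{i+1}$. Hence
\begin{equation}\label{eq:fibre}
\text{at most $R^{o(1)}M_N/M_j$ paths have a given $T_0$ and a given interval of level $j$.}
\end{equation}
So a $(0,0,b)$-cell has mass at most $R^{o(1)}/M_j$, while at most $R^{o(1)}M_j\#X$ of them are occupied. It follows that $\phi(0,0,b)=-m(b)$. In particular $F(0,0)=0$, and \eqref{eq:submod} with $\mathbf p=(0,0,b)$ gives
\begin{equation}\label{eq:dir}
\phi(a,c,b)-\phi(a,c,b')\ge m(b')-m(b).
\end{equation}

The tile $T_j$ of an element and its $(b,2b,b)$-cell determine each other up to $O(K^{2\delta})$ choices. The elements with a given $T_j$ have mass at most $R^{o(1)}P_j/M_j$, and at most $R^{o(1)}M_j\#X/P_j$ tiles occur. Therefore
\begin{equation}\label{eq:Pj}
P_j=R^{F(b,b)+m(b)+o(1)} .
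\end{equation}

Now consider a $(b',2b,b')$-cell. It determines $T_{j'}$ up to $O(K^{2\delta})$ choices. For $j\le i<j'$, it confines $T_i$ to $O(K^\delta)$ slabs of height $K^{2i}$. By Lemma \ref{lem:step}(c), there are $\preceq K/D_i$ choices of $T_i$ once $T_{i+1}$ is known. So the cell has mass at most
\[
R^{o(1)}P_jM_{j'}^{-1}\prod_{j\le i<j'}(K/D_i).
\]
In view of \eqref{eq:Pj} and the definition of $G$, this means
\begin{equation}\label{eq:bessel}
G(2b')-G(2b)\le\phi(b',2b',b')-\phi(b',2b,b').
\end{equation}

\smallskip
\emph{Step 4: the axioms.} Put $c=a+b$. In (P1), $0\le k$ and $\cN\le2y$ are clear. The inequality $k\le\cN$ is \eqref{eq:submod} with $\mathbf p=(a-y,c,b+y)$, $\mathbf q=(a-y,c-y,b)$ and $\mathbf r=(a,c,b)$. Property (P2) follows from \eqref{eq:paths} and \eqref{eq:Pj}.

Since $b+y\le c/2\le a-y$, \eqref{eq:time} and \eqref{eq:bessel} give
\[
k(a,b;y)\ge\phi(\tfrac c2,c,\tfrac c2)-\phi(\tfrac c2,c-y,\tfrac c2)\ge G(c)-G(c-y).
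\]
The second inequality in (P3) is \eqref{eq:dir}. For (P4), split the difference defining $k(a,b;y+y')$ at the time exponent $c-y$, and apply \eqref{eq:time} to both parts.

For (P5) we may assume $\beta,y>0$; then $\beta\le2$ and $\gamma\le1$ by (P1). Approximate $a,b,y$ by grid values and put $\rho=R^{-y}$. Take an occupied $(a,c,b)$-cell and map its parallelogram affinely onto the unit square. The occupied $(a-y,c-y,b)$-cells in it become $\rho$-squares. By the hypothesis on $\cN$, they form a $(\rho,\beta,R^{o(1)})$-set. To each element associate the line through $(x,t)$ with direction $(-2\xi,1)$. The occupied $(a-y,c,b+y)$-cells then become essentially distinct $\rho$-tubes, $R^{F(a,b)-F(a-y,b+y)+o(1)}$ in number. The elements of each square supply $R^{e+o(1)}$ of these tubes, where
\[
e=F(a-y,b)-\phi(a-y,c-y,b+y).
\]
Their directions form a $(\rho,\gamma,R^{o(1)})$-set, by \eqref{eq:dir} and the hypothesis on $m$. Theorem \ref{thm:RW} gives
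\[
F(a,b)-F(a-y,b+y)-e\ge\min\{\beta,\tfrac{\beta+\gamma}2,1\}\,y .
\]
The left side equals $\cN(a,b;y)-k(a,b;y)$, so (P5) holds.

\smallskip
\emph{Step 5: the conclusions.} The mass of $\Omega^*$ gives $\#X=R^{F(1,0)+o(1)}$. For (ii), fix an element of $\Omega^*$ and take the $(a,a+b,b)$-cells containing it. Their parallelograms $L_\tau Q$ lie in a single $U\in\U_\tau$. By \eqref{eq:fibre}, such a cell has mass at most $R^{o(1)}\mu(L_\tau Q)/M_j$, which proves (ii).

For (i), write $F_b=F(1-b,b)$ and $S_\tau^2=\sum_{\theta\subset\tau}|f_\theta|^2$. Consider an occupied $(1-b,1,b)$-cell, with interval $\tau$ and parallelogram $U$. Its elements have at least $R^{F_b-F_{1/2}-o(1)}$ distinct final tiles $T$. Each of them satisfies $KT\subset U':=CKU$. By Bernstein's inequality and the decay of $\chi$, each also satisfies
\[
\int_{KT}\chi_T^2|f_\theta|^2\gtrsim\lambda_N^2R^{3/2},\qquad\lambda_N^2=\lambda^2R^{-m(1/2)-d(1/2)+o(1)} .
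\]
We sum over $T$ and divide by $|U'|=R^{2-b+o(1)}$. By the definitions of $G$ and $V$,
\[
\frac1{|U'|}\int_{U'}S_\tau^2\ge\lambda^2R^{-V(1-b,b)-o(1)} .
\]
There are $R^{-F_b+o(1)}\#X$ such cells. For fixed $\tau$ the sets $U'$ overlap $O(K^2)$ times, and $\sum_\tau S_\tau^p\le(Sf)^p$. H\"older's inequality therefore gives
\[
1\gtrsim\|Sf\|_p^p\ge\lambda^p\,\#X\,R^{2-b-F_b-\frac p2V(1-b,b)-o(1)} .
\]
Since $2-b-F_b=1-G(1)+V(1-b,b)$, this is (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that the theorem fails, with a loss $R^\eps$, along a sequence $R\to\infty$. Normalize $H$ so that the supremum over $\U$ equals $1$. Taking $|\tau|=1$ shows that $H(q)\le R^4$ for every unit dyadic square $q$.

For a dyadic square $B$ of side $R$, let $\chi_B$ be the corresponding rescaled copy of $\chi$. Since $\sum_B|\chi_B|^p\les1$, we may replace $f$ by $\chi_Bf$ for a suitable $B$, enlarging $C_0$. We may then assume that $\|Sf\|_p=1$ and $\|f\|_{L^p(B,Hdx)}\gtrsim R^\eps$. Dyadic pigeonholing gives numbers $h>0$ and $\lambda\ge R^{-10}$, and a set $X$ of unit squares in $B$, such that
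\begin{equation}\label{eq:fail}
H(q)\sim h\ \text{ and }\ \amp(q)\ge\lambda\ \text{ for }q\in X,\qquad h\lambda^p\,\#X\ge R^{\eps}.
\end{equation}
Apply Proposition \ref{prop:extract} with $d\mu=h^{-1}Hdx$. With $\Gamma=G(1)-1+r\min_bV(1-b,b)$, we have $\lambda^p\#X\le R^{\Gamma+o(1)}$.

Fix $\eta>0$ and let $b_*$ minimize $m(b)-\eta b$. Put $L=1-2b_*$ and $P(a)=F(a,b_*)+m(b_*)$. Then
\[
G(2b_*)=P(b_*)-b_*+O(\eta),\qquad V(b_*,b_*)=O(\eta).
\]
We apply Proposition \ref{prop:profile} to the rescaled profile of Section \ref{sec:rescale}. (If $L=0$, the next two inequalities are immediate.) Since $\max\{r,1-2\nu+r\nu\}=1+p\sigma_0(\alpha,p)$, part (ii) gives, for every $\alpha\in[\frac12,2]$,
\begin{equation}\label{eq:G1}
\Gamma\le\max_{b_*\le a\le1-b_*}\big[P(a)-\alpha(a-b_*)\big]-3b_*+Lp\,\sigma_0(\alpha,p)+O(\eta).
\end{equation}
For a broad profile, part (i) implies $G(1)-1+rV(1,0)\le(1-\frac p4)(F(1,0)-2)$. Applied to the rescaled profile, this gives
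\begin{equation}\label{eq:G2}
\Gamma\le\frac p4\big(P(b_*)-3b_*\big)+\Big(1-\frac p4\Big)\big(P(1-b_*)-2+b_*\big)+O(\eta).
\end{equation}

Let $\tau$ and $U$ be given by Proposition \ref{prop:extract}(ii) at $b=b_*$. Up to factors $R^{o(1)}$, we have $|T|=R^{3b_*}$ for $T\in\T_\tau$, $|U|=R^{2-b_*}$, and $R|\tau|^2=R^L$. Thus \eqref{eq:G1} and \eqref{eq:G2} show that
\[
hR^\Gamma\le R^{O(\eta)+o(1)}\min\{\kappa^*_{p,H}(U),\kappa_{p,H}(U)\}^p\le R^{O(\eta)+o(1)} .
\]
For small $\eta$ this contradicts \eqref{eq:fail}. \qed

\section{Broad estimates}\label{sec:broad}

We prove Theorem \ref{thm:broad}. Suppose that it fails along a sequence $R\to\infty$. Dividing $A$ by a constant, we may assume that $g$ is supported in $[0,1)$ and on every third interval of $\Sigma$. We may also assume that $X$ consists of dyadic squares and lies in a dyadic square $B$ of side $R$. Normalize $R\|g\|_2^2=1$ and put $f_\theta=\chi_BE(g1_\theta)$, so that $\|Sf\|_2\les1$. By pigeonholing, there are $\lambda\ge R^{-2}$ and a set $X'$ of squares of $X$, each containing a point $z_q$ with $\Br_AEg(z_q)\ge\lambda$, such that
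\[
\|\Br_AEg\|_{L^2(X)}^2\le R^{o(1)}\lambda^2\,\#X'.
\]

We repeat the proof of Proposition \ref{prop:extract} with $p=2$ and with $\mu$ equal to Lebesgue measure on $X$, but we choose the first steps of the paths by hand. Let $j_0$ be the first level whose intervals are no longer than those of $\Sigma$. For each $q\in X'$, there are at least $A$ intervals $\tau$ of level $j_0$ with $|f_\tau(z_q)|\gtrsim\lambda/K$. Pigeonholing from the leaves to the root, we retain $R^{-o(1)}A$ of them so that each of their ancestors of level $j<j_0$ has between $n_j$ and $2n_j$ retained children. At the cost of a factor $R^{o(1)}$ in $\#X'$, the $n_j$ do not depend on $q$.

For $j<j_0$, extend a path starting at $q$ by the tiles that contain $z_q$ and belong to the retained children. Put $D_j=1$, and take $\lambda_0$ to be a small multiple of $\lambda/K$. With $D_j=1$, the bounds (b) and (c) of Lemma \ref{lem:step} are trivial, and we have $\amp(T_{j_0})\ge\lambda_0\ge\lambda_{j_0}$. From level $j_0$ on, the construction proceeds as before, and the rest of the proof is unchanged.

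We obtain a profile with
\[
\lambda^2\#X'\le R^{G(1)-1+o(1)},\qquad\#X'=R^{F(1,0)+o(1)},\qquad m(\eps)\ge\eps'.
\]
Moreover $F(a,0)\le a$, by Proposition \ref{prop:extract}(ii) and the hypothesis on $X$. Let $b_*$ minimize $m(b)-\eps'b$. This function is positive for $b\ge\eps$, so $b_*\le\eps$. The rescaled profile is broad, and its functions $F$ and $G$ differ from the original ones by $O(\eps)$. Proposition \ref{prop:profile}(iii) gives $3G(1)\le F(1,0)+O(\eps)$. Hence
\[
\|\Br_AEg\|_{L^2(X)}^2\le R^{O(\eps)+o(1)}|X|^{1/3}\|g\|_2^2,
\]
which is a contradiction if $C$ is large enough. \qed

\section{Examples for lower bounds}\label{sec:ex}

\subsection{The ball and the tube}
Let each $\widehat{f_\theta}$ be an $L^1$-normalized bump function, and let $H$ be a multiple of $1_{B_1}$. Then $\|f\|_{L^p(Hdx)}\gtrsim R^{1/2}$ and $\|Sf\|_p\les R^{2/p}$; see \cite[Example 2]{KK}. This gives the first term of $\sigma(\alpha,p)$.

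Next let $f$ be a single wave packet on a tile $T\in\T_\theta$, and let $H=R^{-e/2}1_T$ with $e=\max(2-\alpha,3-2\alpha)$. Since
\[
|T\cap B_\rho(z)|\les\min\{\rho^2,R^{1/2}\rho,R^{3/2}\}\le R^{e/2}\rho^\alpha,
\]
we have $\inn{H}_\alpha\les1$. This gives the third term.

The corresponding lower bounds for Corollary \ref{cor:freq}, and the first two terms of each threshold in Corollary \ref{cor:fls}, are established in \cite[Section 6]{KK}.

\subsection{The lattice}
The remaining term matters only for $\frac12\le\alpha<2$. It comes from the example of Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV}, used for square functions in \cite[Section 3.1]{KK}. We shift it in time so that the initial datum is also small in $L^p$.

Let $c_0>0$ be small and $n=\lfloor c_0R^{(2-\alpha)/3}\rfloor$. Take a nonzero $\varphi$ with $\widehat\varphi\ge0$ smooth and supported in $[-1,1]$, and put
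\[
u(x)=\varphi(x/R)\sum_{0\le l\le n/2}e^{i(lx/n-t_0l^2/n^2)} .
\]
The equations $l_1+l_2=l_3+l_4$ and $l_1^2+l_2^2=l_3^2+l_4^2$ have $O(n^2)$ common solutions in this range. Averaging over $t_0\in[0,2\pi n^2]$, we can therefore choose $t_0$ so that $\|u\|_p\les n^{1/2}R^{1/p}$ for $2\le p\le4$.

Let $Y$ be the $c_0$-neighborhood of $2\pi n\Z\times(t_0+2\pi n^2\Z)$, intersected with $[0,c_0R]^2$. Then $|Y|\sim R^2n^{-3}\sim R^\alpha$ and $|e^{-it\partial_x^2}u|\gtrsim n$ on $Y$. For $1\le\rho\le R$,
\[
|Y\cap B_\rho(z)|\les\max(1,\rho/n)\max(1,\rho/n^2)\les\rho^\alpha .
\]
Here the last inequality holds at both endpoints, and the middle expression is logarithmically convex in $\log\rho$. Thus $\inn{1_Y}_\alpha\les1$, and
\begin{equation}\label{eq:lattice}
\|e^{-it\partial_x^2}u\|_{L^p(Y)}\gtrsim R^{\frac1p-(2-\alpha)(\frac1p-\frac16)}\|u\|_p .
\end{equation}
This completes the proof of Corollary \ref{cor:freq}. For $f=\psi(t/R)e^{-it\partial_x^2}u$, each $\theta$ carries $O(1)$ of the frequencies $l/n$, so $\|Sf\|_p\les n^{1/2}R^{2/p}$. This gives the second term of $\sigma(\alpha,p)$ and completes the proof of Theorem \ref{thm:sharp}.

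For Corollary \ref{cor:fls}, use the same example at scale $R^2$, so that $n^3\sim R^{4-2\alpha}$. Define $\mu$ by $d\mu_R=R^{-\vartheta}1_Y\,dxdt$, with $\alpha$ and $\vartheta$ as in \eqref{eq:vartheta}. An $a\times b$ rectangle meets $Y$ in measure
\[
\les\omega_n(\min(a,R^2))\,\omega_{n^2}(\min(b,R^2)),\qquad\omega_n(a)=\max\{\min(a,1),\,a/n\}.
\]
A Euclidean ball of radius $\rho$ corresponds to $(a,b)\sim(R\rho,R^2\rho)$, and a parabolic one to $(a,b)\sim(R\rho,R^2\rho^2)$. By logarithmic convexity, it suffices to check the ball conditions at the following radii.
\begin{itemize}
\item In the Euclidean case, at $\rho=R^{-2},R^{-1},1,R$, the bounds are $R^{-1}$, $\max(1,R/n^2)$, $R^{2\alpha-1}$ and $R^{2\alpha}$. Each is $\les R^\vartheta\rho^\alpha$.
\item In the parabolic case, at $\rho=R^{-1},1,R$, the bounds are $1$, $R^{2\alpha-1}$ and $R^{2\alpha}$. Each is $\les R^\beta\rho^\beta$.
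\end{itemize}
So $\mu$ is admissible up to a constant. Rescaling \eqref{eq:lattice} shows that \eqref{eq:fls} requires
\[
\gamma\ge-2(2-\alpha)\Big(\frac1p-\frac16\Big)+\frac{3-\vartheta}p,
\]
which is the third term of each threshold. \qed

\appendix

\section{Proof of Lemma \ref{lem:step}}\label{sec:step}

By parabolic rescaling we may assume that $\tau=[0,1)$. The tiles of $Y$ are then unit squares $q$, and the tiles of the next level are $K\times K^2$ parallelograms. For $W\in\T_{\tau'}$ with $|\tau'|=K^{-1}$, put $f_W=\chi_W^2f_{\tau'}$, and write $f_\V=\sum_{W\in\V}f_W$. Then $f_\tau=\sum_Wf_W$ and $|f_W|\le\amp(W)|\chi_W|$, with $\amp(W)\les R^{1/2}$.

The tiles with $\amp(W)\le R^{-100}$ contribute negligibly. By pigeonholing, there is $\varrho$ such that the family $\W_0=\{W:\varrho\le\amp(W)<2\varrho\}$ satisfies
\[
\|\chi_qf_{\W_0}\|_\infty\ge\lambda_0:=\lambda/(C\log R)
\]
for a fraction $\gtrsim1/\log R$ of the squares $q\in Y$.

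For $\V\subset\W_0$ let $\V(q)=\{W\in\V:q\to W\}$. This set depends only on $\widehat q$ and has $O(K^{1+2\delta})$ elements. The decay of $\chi_W$ on $2\widehat q$, and of $\chi_q$ off $2\widehat q$, gives
\begin{equation}\label{eq:tail}
\|\chi_q(f_\V-f_{\V(q)})\|_\infty\le R^{-100}.
\end{equation}

We construct sets $Y_0\supset Y_1\supset\cdots$ and $\W_0\supset\W_1\supset\cdots$, and dyadic numbers $n_0\ge n_1\ge\dots\ge1$, such that $\#Y_i\ge(C\log R)^{-i-2}\#Y$ and
\[
\|\chi_qf_{\W_i}\|_\infty\ge\lambda_i:=2^{-i}\lambda_0,\qquad n_i\le\#\W_i(q)<2n_i\qquad(q\in Y_i).
\]
For $i=0$ this takes one more pigeonholing. Given stage $i$, call $W\in\W_i$ \emph{heavy} if $q\to W$ for more than
\[
\nu_i=K^{3+2\delta}\big(n_i\varrho^2/\lambda_i^2\big)^3
\]
squares $q\in Y_i$. The set $\V$ of heavy tiles has at most $2n_i\#Y_i/\nu_i$ elements.

Let $Z$ be the set of $q\in Y_i$ with $\|\chi_qf_\V\|_\infty\ge\lambda_i/2$. For $q\in Y_i$, a point of $2\widehat q$ lies in fewer than $2n_i$ of the dilates $K^{\delta/2}W$ with $W\in\V$. Bernstein's inequality, the decay of $\chi_q$, and Theorem \ref{thm:RD} give
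\[
\lambda_i^6\,\#Z\les\int_{\bigcup_{q\in Z}2\widehat q}|f_\V|^6\le C_\delta K^\delta n_i^2\varrho^6K^3\,\#\V\le2C_\delta K^{-\delta}\lambda_i^6\,\#Y_i .
\]
As $K$ is large, $\#Z\le\frac12\#Y_i$. Put $\W_{i+1}=\W_i\setminus\V$. Then $\|\chi_qf_{\W_{i+1}}\|_\infty\ge\lambda_{i+1}$ for $q\in Y_i\setminus Z$, and for these $q$ the set $\W_{i+1}(q)$ is nonempty by \eqref{eq:tail}. Pigeonholing its cardinality produces $Y_{i+1}$ and $n_{i+1}$.

Since $1\le n_i\les K^{1+2\delta}$, there is an index $i=O(N)$ with $n_{i+1}\ge K^{-\delta}n_i$. Set
\[
Y'=Y_{i+1},\qquad\W=\W_{i+1},\qquad n=n_{i+1},\qquad D_0=\frac{\lambda^2}{n\varrho^2}.
\]
Then $\#Y\preceq\#Y'$ and $\lambda\preceq\lambda_{i+1}$. No tile of $\W$ was heavy at stage $i$, and $\nu_i\preceq(K/D_0)^3$. This is (b) with $D_0$ in place of $D$. By \eqref{eq:tail} and the triangle inequality, $\lambda\preceq n\varrho$, so $D_0\preceq n$.

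For (c), fix a dyadic square of side $K$ containing a member $q$ of $Y'$. The function $\tilde f=f_{\W(q)}$ is the same for all such $q$. For fixed $t$, the functions $f_W(\cdot,t)$ belonging to different intervals have boundedly overlapping Fourier supports. For a single interval, $\sum_W|\chi_W|\les1$. Hence
\[
\sup_t\int|\tilde f(x,t)|^2dx\les Kn\varrho^2 .
\]
Suppose that one row of the square contains $n'$ members of $Y'$. Summing over them and using \eqref{eq:tail} and Bernstein's inequality, we get
\[
n'\lambda^2\preceq\sum_q\|\chi_q\tilde f\|_2^2\les\sup_t\int|\tilde f(x,t)|^2dx\les Kn\varrho^2 .
\]
So $n'\preceq K/D_0$. In a given row, the squares $q$ with $q\to W$ lie in $O(K^\delta)$ squares of side $K$. This proves (c) with $D_0$ in place of $D$.

Finally, let $D$ be the least dyadic number with $D\ge\max(1,D_0)$. Then $D\preceq n$ and $\lambda^2/(nD)\le\varrho^2$, which gives (a). If $D_0\ge1$, then (b) and (c) have just been proved. If $D_0<1$, then $D=1$ and they are trivial. \qed

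\end{document}
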